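\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}

\begin{document}
\title{The Noise of the Stochastic Heat Flow is Classified by Area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for the black noises generated by critical stochastic heat flows on Riemannian surfaces. Two such noises are isomorphic exactly when the surfaces have the same area, whatever their curvature, topology and coupling constants. One embeds in another exactly when its area is not larger. We also show that flows with different coupling constants, obtained from the same white noise, are deterministic functions of each other, and that the noise of the planar flow is self-similar.
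\end{abstract}
\maketitle

\section{Introduction}

\subsection{SHF formulation}
Gu and Tsai \cite{GT} showed that the critical 2$d$ Stochastic Heat Flow (SHF) of \cite{CSZ,Tsai} generates a black noise. Here we determine what this noise remembers of the equation it came from. We vary both the coupling constant and the underlying surface, and find that only the area survives.

A \emph{surface} $M$ is a smooth, complete, two-dimensional Riemannian manifold without boundary, with finitely many components and bounded geometry. The last condition means that the injectivity radius is positive and that the curvature and each of its derivatives are bounded. Examples are closed surfaces, cylinders, and the Euclidean and hyperbolic planes. Write $|M|\in(0,\infty]$ for the area, $d$ for the distance, and $q_t(x,y)$ for the heat kernel of $\frac12\Delta$. The heat kernel on $\R^2$ is $p_t$.

Fix a radial, nonnegative $\varphi\in C_c^\infty(\R^2)$ of integral one, and put $\varphi_\e(x,z)=\e^{-2}\varphi(d(x,z)/\e)$. Given a white noise $\xi$ on $\R\times M$, let $\xi_\e(t,x)=\int\varphi_\e(x,z)\xi(t,z)\,\d z$ and consider the It\^o equation
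\begin{equation}\label{she}
\partial_tZ^\e_{s,t}=\tfrac12\Delta Z^\e_{s,t}+\sqrt{\beta_\e}\,Z^\e_{s,t}\,\xi_\e,
\qquad Z^\e_{s,s}(x,\cdot)=\delta_x .
\end{equation}
The coupling lies in the critical window, with parameter $\theta\in\R$:
\begin{equation}\label{beta}
\frac1{\beta_\e}=\frac{|\log\e|}{2\pi}-\frac{\theta+c_\varphi}{4\pi}+o(1).
\end{equation}
Here $c_\varphi=2\gamma-2\log2+2\iint(\varphi\star\varphi)(x)\log|x-x'|\,(\varphi\star\varphi)(x')\,\d x\,\d x'$, and $\gamma$ is Euler's constant. Write $Z^\e_{s,t}(g,g')=\iint g(x)Z^\e_{s,t}(x,y)g'(y)\,\d x\,\d y$.

\subsection{Main result}
Following \cite{Tsi04}, a \emph{noise} is a probability space with a measure-preserving flow of time shifts and a generating family of $\sigma$-algebras $\F_{s,t}$, $s<t$. The shifts translate this family, and $\F_{s,t}$ and $\F_{t,u}$ are independent and together generate $\F_{s,u}$. We work modulo null sets. A nontrivial noise is \emph{black} if $X=0$ is the only $L^2$ variable with $\EE[X|\F_{s,u}]=\EE[X|\F_{s,t}]+\EE[X|\F_{t,u}]$ for all $s<t<u$.

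An \emph{embedding} of a noise $\N'$ in a noise $\N$ is a measure-preserving homomorphism of measure algebras that commutes with the shifts and maps each $\F'_{s,t}$ into $\F_{s,t}$. It is an \emph{isomorphism} if it maps each $\F'_{s,t}$ onto $\F_{s,t}$.

The next proposition defines the objects to be classified. For $M=\R^2$ it is due to \cite{Tsai,GT}. The general case comes out of the proof of our theorem.

\begin{proposition}\label{p.exist}
For every surface $M$, the variables $Z^\e_{s,t}(g,g')$, with $s<t$ and $g,g'\in C_c(M)$, converge in finite-dimensional distributions as $\e\to0$. The limit depends on $\beta_\e$ only through $\theta$. With $\F_{s,t}$ generated by the limiting variables indexed by subintervals of $[s,t]$, it defines a black noise $\N(M,\theta)$.
\end{proposition}

\begin{theorem}\label{t.main}
Let $M,M'$ be surfaces and $\theta,\theta'\in\R$.
\begin{enumerate}
\item $\N(M',\theta')$ is isomorphic to $\N(M,\theta)$ if and only if $|M'|=|M|$.
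\item $\N(M',\theta')$ embeds in $\N(M,\theta)$ if and only if $|M'|\le|M|$.
\end{enumerate}
\end{theorem}

We may therefore write $\N_A$ for the noise of any surface of area $A\in(0,\infty]$. The noise studied in \cite{GT} is $\N_\infty$.

\begin{corollary}\label{c.main}
\leavevmode
\begin{enumerate}
\item Solve \eqref{she} with two parameters $\theta,\theta'$, on the same surface and with the same $\xi$. The solutions converge jointly in finite-dimensional distributions, and the two limits generate the same $\sigma$-algebra on every time interval.
\item The independent product $\N_A\otimes\N_B$ is isomorphic to $\N_{A+B}$. Stretching time by $\lambda>0$ turns $\N_A$ into $\N_{\lambda A}$.
\end{enumerate}
In particular, the noise of the planar SHF is isomorphic to all its time rescalings, to its own square, and to the noise of the hyperbolic plane.
\end{corollary}

\begin{proof}
For (1), apply Proposition~\ref{p.transfer} below in both directions, with the same identification $\psi$ for the two equations. For (2), note that on a disjoint union \eqref{she} splits into independent equations. Multiplying both time and the metric tensor by $\lambda$ gives \eqref{she} on a surface of area $\lambda A$, with the same coupling and with $\sqrt\lambda\,\e$ in place of $\e$. By \eqref{beta}, this replaces $\theta$ by $\theta-\log\lambda$. The claims now follow from the ``if'' half of Theorem~\ref{t.main}.
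\end{proof}

\subsection{Discussion on the invariant}
The white noises on $\R\times M$ are all isomorphic as noises in time, because the Hilbert spaces $L^2(M)$ are. Thus the area becomes visible only in the limit. It plays the part that entropy plays for Bernoulli shifts \cite{Orn}: it is additive, it is monotone under embeddings, and it is a complete invariant. Three observations explain why.

\emph{The coupling constant is forgotten.} Changing $\beta$ to $\beta'$ multiplies the $k$th Wiener chaos of $Z^\e$ by $(\beta'/\beta)^{k/2}$. The degree $k$ is of order $|\log\e|$ and has no meaning in the limit. However, $k/|\log\e|$ can be recovered by counting the gaps longer than $\delta$ between the $k$ time variables, for small fixed $\delta$. These gaps are visible in the limit.

\emph{Curvature and topology are forgotten.} The space-time sets that carry the chaos expansion are very sparse: they meet only about $|\log h|$ time intervals of length $h$. Errors of size $h^\alpha$ at time scale $h$ therefore do not accumulate. Up to such errors, every surface can be cut up and rearranged into a flat strip.

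\emph{The area is remembered.} On a suitable part of the chaos expansion, a time interval of length $h$ interacts with the rest of the noise through about $|M|/h$ degrees of freedom. An embedding cannot reduce this number. We only count up to constant factors, and scaling then removes the constants.

\subsection{Some related literature}
The critical window was found in \cite{BC}, and all moments were obtained in \cite{GQT}. The SHF was constructed in \cite{CSZ} and characterized in \cite{Tsai}, where its study as a noise is proposed as a further direction. Its independence from the driving noise is proved in \cite{GT,CD}. For recent developments see \cite{DHP,KPZ}. Clark and Tsai \cite{CT} pass from $\theta$ to $\theta'>\theta$ by a conditional Gaussian multiplicative chaos, which adds fresh randomness. The coupling in Corollary~\ref{c.main} is different: it adds none and is invertible.

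Black noises originate in \cite{TV}. Examples come from coalescing and sticky flows \cite{Tsi03,LR,EF}, percolation \cite{SS}, and the directed landscape \cite{HP,GGH}. We know of no earlier isomorphism classification for the noises of the SHF.

Several ingredients are borrowed. The renewal structure of the second moment, and the grouping of the chaos expansion by time intervals, come from \cite{CSZ19,CSZ}. That damping the chaos shifts $\theta$ is computed in \cite[Appendix~A]{GT}. Our notion of strong convergence is a version of Tsirelson's coarse $L^2$ space \cite{Tsi03}, and the use of spectral sets to distinguish noises is also his. Lemma~\ref{l.dense} rests on the Taylor expansion of \cite{GT}. The flattening in the appendix is a quantitative construction in the spirit of \cite{Alb,KSS,GGHa}.

\section{Proof of Theorem~\ref{t.main}: the embeddings}

\subsection{Reduction to a transfer principle}\label{s.red}
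Fix a white noise $\xi$ on $\R\times\R^2$. The \emph{reference equation} is \eqref{she} on $\R^2$ with $\beta_\e=2\pi/|\log\e|+\pi c_\varphi/|\log\e|^2$, so that $\theta=0$. Its solution $Z^{0,\e}$ converges in law to the planar SHF $Z^0$ \cite[Proposition~1.5]{Tsai}, and all moments of $Z^{0,\e}_{s,t}(g,g')$ converge \cite[Theorem~1.6]{GQT}. Let $\Omega$ be the probability space of $Z^0$, with its $\sigma$-algebras $\F_{s,t}$. Unmarked norms are $L^2$ norms.

We say that $\xi$-measurable variables $Y^\e$ \emph{converge strongly} to $Y\in L^2(\Omega)$ if the following holds. For each $\eta>0$ there is a bounded continuous function $\Psi$ of finitely many coordinates $Z_{s,t}(g,g')$, $g,g'\in C_c(\R^2)$, such that
\[
\|Y-\Psi(Z^0)\|\le\eta,\qquad \limsup_{\e\to0}\|Y^\e-\Psi(Z^{0,\e})\|\le\eta .
\]
Strong convergence implies joint convergence in law and convergence of inner products. It is preserved by Lipschitz functions of finitely many variables. By truncation, it is also preserved by products of independent variables, and it holds for the coordinates of $Z^{0,\e}$. Finally, suppose that $Y_n^\e\to Y_n$ strongly and $\lim_n\limsup_\e\|Y^\e-Y^\e_n\|=0$. Then $Y_n$ converges in $L^2$, and $Y^\e$ converges strongly to its limit.

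The following lemma, proved in the appendix, lets us drive every surface by $\xi$. Put $\alpha=1/20$.

\begin{lemma}\label{l.flat}
Let $M$ be a surface and $D=(0,1)\times(0,|M|)$. There are $r_0>0$, a partition of $M$ into sets $M_j$ with $B(o_j,r_0/2)\subset M_j\subset B(o_j,r_0)$, and an area-preserving bijection $\psi:M\to D$, modulo null sets, with the following properties. Each $D_j=\psi(M_j)$ is a rectangle $(0,1)\times(a_{j-1},a_j)$. If the kernels of $M$ are transported by $\psi$ and extended by zero to $\R^2\times\R^2$, then, uniformly in $j$ and $t,\e\in(0,1)$,
\begin{equation}\label{flat}
\int_{D_j\times\R^2}|q_t-p_t|\le Ct^\alpha,\qquad
\int_{D_j\times\R^2}|\varphi^M_\e-\varphi^{\R^2}_\e|\le C\e^\alpha .
\end{equation}
\end{lemma}

A \emph{model} consists of a surface, such a map $\psi$, and a coupling satisfying \eqref{beta}. We identify the surface with $D$ and drive \eqref{she} by the restriction of $\xi$ to $\R\times D$. We also count the reference equation as a model, with $D=\R^2$. A model $a$ is \emph{convergent} if all $Z^{a,\e}_{s,t}(g,g')$ converge strongly. In that case the limits generate $\sigma$-algebras $\F^a_{s,t}$ on $\Omega$.

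\begin{proposition}\label{p.transfer}
Let $a$ be a convergent model, and let $b$ be a model, other than the reference one, with $D^b\subset D^a$. Then $b$ is convergent, and $\F^b_{s,t}\subset\F^a_{s,t}$ for all $s<t$.
\end{proposition}

Taking $a$ to be the reference model shows that every model is convergent. Strong limits commute with time shifts. The proposition thus gives an embedding when $|M'|\le|M|$, and equality of the $\sigma$-algebras when $|M'|=|M|$. This is the ``if'' half of Theorem~\ref{t.main}.

\subsection{Second moment bounds}
We work in a bounded time interval of length $T$. Constants may depend on $T$ and on the models, and $\e$ is small. On a surface, balls have at most exponential volume growth, and for $t\le2T$,
\begin{equation}\label{heat}
q_t(x,y)\le Ct^{-1}e^{-d(x,y)^2/Ct},\qquad
\big|q_t(x,y)-(2\pi t)^{-1}e^{-d(x,y)^2/2t}\big|\le C .
\end{equation}
These are the Gaussian upper bound and the first-order parametrix estimate; see \cite{CLY,Cha}. Also, $\int\varphi_\e(x,z)\,\d z=1+O(\e^2)$.

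A \emph{path} is a finite sequence $\x=((t_j,x_j))_{j=1}^k$ with $t_1<\dots<t_k$. Its \emph{gaps} are $\ell_j=t_{j+1}-t_j$. For a function $F$ of paths, define the series of It\^o integrals
\begin{equation}\label{chaos}
I^\e(F)=\sum_{k\ge1}\beta_\e^{k/2}\int F(\x)\prod_{j<k}q_{\ell_j}(x_j,x_{j+1})\prod_{j\le k}\xi_\e(t_j,x_j)\,\d t_j\,\d x_j .
\end{equation}
Put $\Phi(x,x')=\int\varphi_\e(x,z)\varphi_\e(x',z)\,\d z$. Then $\|I^\e(F)\|^2$ is the integral of $F(\x)F(\x')$, over pairs of paths with the same times, against the density
\begin{equation}\label{density}
\beta_\e^k\,\Phi(x_1,x_1')\prod_{j<k}\Big[q_{\ell_j}(x_j,x_{j+1})\,q_{\ell_j}(x'_j,x'_{j+1})\,\Phi(x_{j+1},x'_{j+1})\Big].
\end{equation}
This density is nonnegative and symmetric. If $\nu^\e$ is its $\x$-marginal, then
\begin{equation}\label{CS}
\|I^\e(F)\|^2\le\int F^2\,\d\nu^\e .
\end{equation}

On each surface fix a weight $w(x)=e^{-Ld(x,O)}$, where $O$ has one point in each component. Take $L$ so large that $w$ is integrable and $\sum_j\sup_{M_j}w<\infty$. For two models, put $\Phi^{ab}(x,x')=\int\varphi^a_\e(x,z)\varphi^b_\e(x',z)\,\d z$. For suitable $C_0,C_1$, the function
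\[
\kappa_\e(t)=\min\{(4\pi t)^{-1},C_0\e^{-2}\}+C_1t^{-1/2}
\]
satisfies, for $t\le T$,
\begin{align}
\iint q^{a_1}_t(x,y)\,q^{a_2}_t(x',y')\,\Phi^{a_3a_4}(y,y')\,\d y\,\d y'&\le\kappa_\e(t),\qquad a_1,\dots,a_4\in\{a,b\},\label{step}\\
\iint q_t(x,y)\,q_t(x',y')\,\Phi(y,y')\,w(y)\,\d y\,\d y'&\le\kappa_\e(t)\,w(x)\quad\text{in a single model}.\label{wstep}
\end{align}
Indeed, the left side of \eqref{step} is the inner product of two functions of the form $\varphi_\e q_t(x,\cdot)$. The squared norm of each is at most $C_0\e^{-2}$. It is also at most $(1+C\e^2)q_{2t}(x,x)\le(1+C\e^2)((4\pi t)^{-1}+C)$. For \eqref{wstep}, use $w(y)\le w(x)e^{Ld(x,y)}$. The additional term is at most $Ct^{-1}w(x)\int q_t(x,y)(e^{Ld(x,y)}-1)\,\d y\le Ct^{-1/2}w(x)$.

Let $m_\e(\lambda)=\int_0^\infty e^{-\lambda t}\kappa_\e(t)\,\d t$. By \eqref{beta} and direct integration, the limit
\begin{equation}\label{Lambda}
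\Lambda(\lambda)=\lim_{\e\to0}\big(\beta_\e^{-1}-m_\e(\lambda)\big)=\tfrac1{4\pi}\log\lambda+O(1),\qquad\lambda\ge1,
\end{equation}
exists. The renewal measure $\varrho_\e=\sum_{k\ge1}\beta_\e^k\kappa_\e^{*(k-1)}$ has Laplace transform $(\beta_\e^{-1}-m_\e(\lambda))^{-1}$ when this is positive. Taking $\lambda$ to be a large constant, or $\lambda=1/t$ for small $t$, gives
\begin{equation}\label{renewal}
\varrho_\e[0,T]\le C,\qquad \limsup_{\e\to0}\varrho_\e[0,t]\le C/|\log t|\quad(t\le\tfrac12).
\end{equation}

Fix the times and an index $j$, and integrate \eqref{density} from both ends towards $j$. By \eqref{step}--\eqref{wstep}, the $\nu^\e$-density of $x_j$ is at most
\begin{equation}\label{onepoint}
2\beta_\e^k\prod_{i<k}\kappa_\e(\ell_i),\qquad\text{and at most}\quad C_B\,w(x_j)\,\beta_\e^k\prod_{i<k}\kappa_\e(\ell_i)\ \text{ on }\{x_1\in B\},
\end{equation}
for each compact subset $B$ of the surface.

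\subsection{Properties of the SHF: clusters and chains}
A \emph{cluster} is a point $\cl=(u,x,v,y)\in(\R\times M)^2$ with $u\le v$. The first and last points of a path form a cluster. If $f$ depends only on this cluster, write $K^\e(f)=I^\e(f)$. Let $G^\e$ be the image of $\nu^\e$ on clusters. By \eqref{onepoint}, for $F\ge0$,
\begin{equation}\label{marginal}
\int\1_{v-u\le t}\,F(u,x)\,\d G^\e\le2\varrho_\e[0,t]\iint F(u,x)\,\d u\,\d x,
\end{equation}
and likewise with $(v,y)$ in place of $(u,x)$. The chaos expansion of \eqref{she} reads
\begin{equation}\label{ZK}
Z^\e_{s,t}(g,g')=\langle g,q_{t-s}g'\rangle+K^\e(f^{g,g'}_{s,t}),\qquad
f^{g,g'}_{s,t}(\cl)=\1_{s<u\le v<t}\;q_{u-s}g(x)\;q_{t-v}g'(y).
\end{equation}

Given a mesh $h>0$, \emph{cell} $i\in\mathbb Z$ is the interval $(ih,(i+1)h)$. A \emph{chain} is a nonempty finite sequence of clusters $\cl_j=(u_j,x_j,v_j,y_j)$, each inside one cell, with the cells strictly increasing. Chains form a countable disjoint union of locally compact spaces. Put
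\[
Q(\cl_1,\dots,\cl_r)=\prod_{j<r}q_{u_{j+1}-v_j}(y_j,x_{j+1}).
\]
Almost every path determines a chain, by recording its first and last point in each cell that it visits. A chain in turn determines a cluster. We use these maps to regard functions of clusters as functions of chains, and functions of chains as functions of paths.

For a function $F$ of chains, let $K_h^\e(F)$ be the series \eqref{chaos} with the kernels between distinct cells omitted. Then
\[
K^\e_h(f_1\otimes\dots\otimes f_r)=\prod_jK^\e(f_j),\qquad I^\e(F)=K_h^\e(FQ),\qquad \|K^\e_h(F)\|^2\le\int F^2\,\d G^\e_h .
\]
Here the $f_j$ live on distinct cells, and $G_h^\e$ is the product of copies of $G^\e$ over the clusters of a chain.

We need a tightness property. Fix $h$ and a compact set $B$. Then
\begin{equation}\label{tight}
\inf_{\mathcal K\text{ compact}}\ \limsup_{\e\to0}\ \nu^\e\big(x_1\in B,\ \text{the chain of $\x$ is not in }\mathcal K\big)=0 .
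\end{equation}
Indeed, only finitely many cells are involved, and \eqref{onepoint} controls the spatial coordinates of the chain. It remains to keep the times away from the cell boundaries. Decompose a path at its first visit to a given interval of length $\eta$. By \eqref{renewal}, \eqref{onepoint} and $\kappa_\e(t)\le C/t$, the paths that make such a visit have mass at most $C\eta|\log\eta|$.

Call $\1_{s<u\le v<t}\,g(x)g'(y)$ \emph{elementary} if $g,g'\in L^2\cap L^\infty$. Call a function of chains \emph{tame on $(s,t)$} if it is a uniform limit of linear combinations of tensor products of elementary functions, all supported in $(s,t)\times E$ for one set $E$ of finite area. Here we ignore null sets of times. By inclusion--exclusion, elementary functions span the step functions of $(u,v)$. Hence a continuous function of chains, with compact support and with times in $(s,t)$, is tame. Unlike continuity, tameness is preserved by area-preserving identifications.

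\begin{lemma}\label{l.cluster}
Let $a$ be a convergent model.
\begin{enumerate}
\item If $F$ is tame on $(s,t)$, then $K^\e_h(F)$ converges strongly to an $\F^a_{s,t}$-measurable limit.
\item $G^\e$ converges vaguely to a measure $G$. For $f\in C_c$, $K^\e(f)$ has a strong limit $K(f)$, and $K$ extends to an isometry from $L^2(G)$ into $L^2(\Omega)$. The identity \eqref{ZK} holds in the limit, and $\F^a_{s,t}$ is generated by the $K(f)$ with $f$ supported in $(s,t)$.
\item Products over distinct cells define an isometry $K_h:L^2(G_h)\to L^2(\Omega)$, where $G_h$ is the product measure on chains, and
\begin{equation}\label{concat}
K(f)=K_h(fQ),\qquad f\in L^2(G).
\end{equation}
In particular, the image of $Q^2G_h$ on clusters is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{CS} and \eqref{marginal}, the strong convergence of $K^\e(f^{g,g'}_{s,t})$ extends to $g,g'\in L^2\cap L^\infty$. Take a partition of $[s,t]$. Let $u^-$ be the partition point just below $u$, and $v^+$ the one just above $v$. By inclusion--exclusion and the semigroup property,
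\[
\1_{s<u\le v<t}\;q_{u-u^-}g(x)\;q_{v^+-v}g'(y)
\]
is a finite linear combination of functions $f^{g_1,g_1'}_{s_1,t_1}$ with $[s_1,t_1]\subset[s,t]$. As the partition is refined, it tends to $\1_{s<u\le v<t}\,g(x)g'(y)$ in $L^2(G^\e)$, uniformly in $\e$. This follows from \eqref{marginal} and $\|q_rg-g\|\to0$ as $r\to0$. So for elementary $f$, $K^\e(f)$ converges strongly to an $\F^a_{s,t}$-measurable limit. Taking products over cells and uniform limits gives (1). Uniform limits also give the strong convergence of $K^\e(f)$ for $f\in C_c$.

In \eqref{density} we have $d(x_j,x_j')\le C\e$ for all $j$. So uniform continuity gives $\|K^\e(f)\|^2-\int f^2\,\d G^\e\to0$ for $f\in C_c$. This proves the vague convergence and the isometry. The measure $G$ inherits the marginal bounds. Hence $f^{g,g'}_{s,t}$ can be approximated by $C_c$ functions supported in $(s,t)$, both in $L^2(G)$ and uniformly in $L^2(G^\e)$. This completes (2).

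The variables $K(f)$ are centered, and those from distinct cells are independent. Therefore $K_h$ is an isometry. Let $f\in C_c$, and let $\chi_n\uparrow1$ be continuous compactly supported cutoffs on chains, eventually equal to one on each compact set. By \eqref{CS} and \eqref{tight},
\[
\lim_n\limsup_\e\|K^\e(f)-K_h^\e(fQ\chi_n)\|=0 .
\]
Thus $K_h(fQ\chi_n)\to K(f)$ in $L^2$. Monotone convergence gives $fQ\in L^2(G_h)$, and \eqref{concat} follows. Taking norms identifies the image of $Q^2G_h$, and density extends \eqref{concat} to $L^2(G)$.
\end{proof}

\subsection{Proving Proposition~\ref{p.transfer}}
Let $f$ be a continuous, compactly supported function of the clusters of $b$, with times in $(s,t)$. By \eqref{marginal} and \eqref{ZK}, it suffices to show that $K^{b,\e}(f)$ converges strongly to an $\F^a_{s,t}$-measurable limit. Write $\beta,\beta'$ for the couplings of $a,b$. In this subsection $I^\e$ is formed with the surface of $b$ and the coupling $\beta$. Then
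\[
K^{b,\e}(f)=I^\e(\rho^kf),\qquad\rho=(\beta'/\beta)^{1/2},
\]
where $k$ is the number of points of the path.

\subsubsection{Changing the coupling constant}
Let $\vartheta=\lim(1/\beta-1/\beta')=(\theta^b-\theta^a)/4\pi$. For small $\delta>0$ set
\[
\zeta(\ell)=1+\frac{2\pi\vartheta}{|\log\delta|}\min\{(\ell/\delta-1)_+,1\},\qquad Y_\delta(\x)=\prod_{j<k}\zeta(\ell_j).
\]
Gaps shorter than $\delta$ do not contribute to $Y_\delta$. So $Y_\delta$ is bounded on our time interval, and it is a continuous function of the chain at any mesh $h\le\delta$. We claim that
\begin{equation}\label{temp}
\lim_{\delta\to0}\limsup_{\e\to0}\|K^{b,\e}(f)-I^\e(fY_\delta)\|=0 .
\end{equation}

Fix $\lambda$ with $\Lambda=\Lambda(\lambda)>|\vartheta|+1$, and put $m_i=\int_0^\infty\zeta(\ell)^i\kappa_\e(\ell)e^{-\lambda\ell}\,\d\ell$ for $i=0,1,2$. By \eqref{CS} and \eqref{onepoint}, the squared norm in \eqref{temp} is at most a constant times
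\begin{multline*}
\sum_{k\ge1}\beta^k\int\Big(\rho^k-\prod_{j<k}\zeta(\ell_j)\Big)^2\prod_{j<k}\kappa_\e(\ell_j)e^{-\lambda\ell_j}\,\d\ell_j\\
=\frac1{1/\beta'-m_0}-\frac2{1/\sqrt{\beta\beta'}-m_1}+\frac1{1/\beta-m_2}.
\end{multline*}
Here we expanded the square and summed three geometric series, which is valid once the denominators are positive. Let $\e\to0$ and then $\delta\to0$. Since $\int_\delta^\infty\kappa_\e(\ell)e^{-\lambda\ell}\,\d\ell=|\log\delta|/4\pi+O(1)$ for small $\e$, we have $m_1-m_0\to\vartheta/2$ and $m_2-m_0\to\vartheta$. Also $1/\beta-1/\sqrt{\beta\beta'}\to\vartheta/2$. By \eqref{Lambda}, all three denominators tend to $\Lambda-\vartheta>0$. This proves \eqref{temp}.

\subsubsection{Changing the surface}
Let $h<1$. Define $\tilde I^\e$ by \eqref{chaos}, with the coupling $\beta$ and the noise $\xi^a_\e$. Use the kernel $q^a$ between points in the same cell, and $q^b$ between points in different cells. For a function $F$ of the chains of $b$, extended by zero, this gives $\tilde I^\e(F)=K^{a,\e}_h(FQ^b)$. We claim that if $F$ vanishes unless the first spatial point lies in a compact set $B$, then
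\begin{equation}\label{geom}
\limsup_{\e\to0}\|I^\e(F)-\tilde I^\e(F)\|^2\le C_B\,\|F\|_\infty^2\,h^\alpha .
\end{equation}

Let $w$ be the weight of $b$, extended by zero. If $a$ is not the reference model, each rectangle $D^b_j$ is covered by a bounded number of the rectangles $D^a_i$. In either case, \eqref{flat} gives
\begin{equation}\label{close}
\iint w(x)\,|q^a_\ell-q^b_\ell|(x,y)\,\d x\,\d y\le C\ell^\alpha,\qquad
\iint w(x)\,|\varphi^a_\e-\varphi^b_\e|(x,z)\,\d x\,\d z\le C\e^\alpha .
\end{equation}

Expand the square in \eqref{geom}. Each of the three terms integrates $F(\x)F(\x')$ against a density of the form \eqref{density}, whose factors carry labels $a$ or $b$. It suffices to bound the $L^1$ distance, on $\{x_1,x_1'\in B\}$, from each such density to the one with all labels $b$. Telescope over the factors $\Phi$ and $q\otimes q$, keeping the label $b$ on everything to the left of the factor being changed.

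Suppose first that the changed factor is $\Phi(x_j,x_j')$. By \eqref{wstep}, the integral over the earlier positions is at most $C\min\{w(x_j),w(x'_j)\}\prod_{i<j}\kappa_\e(\ell_i)$. By \eqref{step}, the integral over the later positions is at most $\prod_{i\ge j}\kappa_\e(\ell_i)$. By \eqref{close}, the remaining integral over $x_j,x_j'$ is at most $C\e^\alpha$. Summing over $j,k$ and the times gives at most $C\e^\alpha\beta^{-1}\varrho_\e[0,T]^2$, which tends to zero.

Suppose next that the changed factor is $q_{\ell}\otimes q_{\ell}$ with $\ell=\ell_j$. The change vanishes unless $\ell<h$. Integrating from both ends as before gives a factor $C\prod_{i\ne j}\kappa_\e(\ell_i)$ and leaves
\[
\int w(x)\,\Phi^{bb}(x,x')\,\big|q^b_\ell(x,y)q^b_\ell(x',y')-q^{a_1}_\ell(x,y)q^{a_2}_\ell(x',y')\big|\,\Phi^{a_3a_4}(y,y') .
\]
Change one heat kernel at a time and bound the other by $C/\ell$. Each $\Phi$ has bounded row and column integrals, and $w(x)\le Cw(x')$ on the support of $\Phi^{bb}$. So \eqref{close} bounds this integral by $C\ell^{\alpha-1}$. Summing over $j,k$ and the times gives at most $C\varrho_\e[0,T]^2\int_0^h\ell^{\alpha-1}\,\d\ell\le Ch^\alpha$. This proves \eqref{geom}.

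\subsubsection{Conclusion}
Given $\eta>0$, choose $\delta$ by \eqref{temp}, and then $h\le\delta$ by \eqref{geom}. Then use \eqref{tight} to choose a continuous compactly supported cutoff $0\le\chi\le1$ on the chains of $b$. These choices can be made so that
\[
\limsup_{\e\to0}\big\|K^{b,\e}(f)-K_h^{a,\e}(fY_\delta\chi Q^b)\big\|\le\eta .
\]
The function $fY_\delta\chi Q^b$ is continuous and compactly supported on the chains of $b$. It is therefore tame on $(s,t)$, and it remains so on the chains of $a$. Lemma~\ref{l.cluster}(1) applies, and letting $\eta\to0$ proves Proposition~\ref{p.transfer}. \qed

\begin{proof}[Proof of Proposition~\ref{p.exist}]
We have seen that every model $a$ is convergent, with $\F^a_{s,t}\subset\F_{s,t}$. If $\vartheta=0$ then $Y_\delta=1$, so \eqref{temp} shows that the $o(1)$ in \eqref{beta} does not affect the limit. The $\sigma$-algebras $\F^a_{s,0}$ and $\F^a_{0,t}$ are independent, and by \eqref{concat} they generate $\F^a_{s,t}$. With the shifts, they thus define a noise. For $X$ measurable with respect to this noise, independence gives $\EE[X|\F^a_{s,t}]=\EE[X|\F_{s,t}]$. Blackness is therefore inherited from the planar SHF \cite[Theorem~1.1]{GT}, provided the noise is nontrivial. It is nontrivial because it contains the noise of a small flat torus, for which $G\ne0$ by \eqref{Jtorus} below and scaling.
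\end{proof}

\section{Proof of Theorem~\ref{t.main}: invariance of the area}

\subsection{Reduction to a rank bound}
Suppose that $\N_{A'}$ embeds in $\N_A$ with $A'>A$. By Section~2 we may decrease $A'$, and so assume that $\lambda=A'/A\in(1,\infty)$. Stretching time as in Corollary~\ref{c.main}(2) shows that $\N_{\lambda^{k+1}A}$ embeds in $\N_{\lambda^kA}$ for every $k$. Hence $\N_n$ embeds in $\N_A$ for every integer $n\ge1$. We will show that this is impossible for large $n$. That proves the ``only if'' half of both parts of Theorem~\ref{t.main}.

From now on $h\to0$ along powers of $1/2$. The $L^2$ space of any noise is the orthogonal sum of spaces $H_S$, over finite sets $S\subset\mathbb Z$. Here $H_S$ is the closed span of the products $\prod_{i\in S}X_i$, where $X_i$ is centered and measurable in cell $i$. Call $i\in S$ \emph{marked} if its predecessor in $S$ is $i-2$ and its successor in $S$ is $i+m$ with
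\[
h^{-1/2}\le m\le h^{-3/4}.
\]
Let $B_i$ be the projection onto the sum of those $H_S$ whose smallest marked element is $i$. The $B_i$ are mutually orthogonal, and every embedding intertwines them. On $K_h(F)$, the projection $B_i$ acts by restricting $F$ to the chains whose set of cells has smallest marked element $i$.

Split a chain in which $i$ is marked into its cluster $\cl=(u,x,v,y)$ in cell $i$ and the remainder $\omega$. Let $(v_-,y_-)$ be the last point of $\omega$ before cell $i$, and $(u_+,x_+)$ the first point after it. Then $u-v_-\in(h,3h)$, and $Q$ is a function of $\omega$ times
\begin{equation}\label{eomega}
e_\omega(\cl)=q_{u-v_-}(y_-,x)\,q_{u_+-v}(y,x_+).
\end{equation}

For the reference model, fix an integer $R\ge1$. Divide $(\text{cell }i)\times\R^2$ into boxes, each the product of an interval of length $h/R$ and a square of side $\sqrt h/R$. Let $P_i$ be the projection onto the closed span of the variables $K(\1_{(u,x)\in\text{box}}\1_{v\in\text{cell }i})$. We let it act on $L^2(\Omega)$ by tensoring with the identity on the other cells.

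\begin{lemma}\label{l.upper}
There is $C$ such that, for every $X\in L^2(\Omega)$ and every $R$,
\[
\limsup_{h\to0}\sum_i\|(1-P_i)B_iX\|^2\le CR^{-2}\|X\|^2 .
\]
\end{lemma}

\begin{lemma}\label{l.lower}
There are $c,C>0$ with the following property. For each $n$, the noise $\N_n$ contains a variable $X_n$, measurable in the time interval $(0,1)$, such that for all small $h$,
\[
\|X_n\|^2\le Cn,\qquad\sum_i\|B_iX_n\|^2\ge cn,\qquad\|(P\otimes1)B_iX_n\|^2\le Ch^2 .
\]
The last bound holds for every $i$ and every rank-one orthogonal projection $P$ on the $L^2$ space of cell $i$.
\end{lemma}

Let us deduce the theorem. Realize $\N_A$ on $\Omega$ by a model $a$ with $D=(0,1)\times(0,A)$. Let $X\in L^2(\Omega)$ be the image of $X_n$ under an embedding of $\N_n$ in $\N_A$. Write $P_i=P_i^{\rm in}+P_i^{\rm out}$, according to whether or not the closed square of a box meets $\overline D$.

Suppose that $f\in C_c$ is supported on $\{x\notin\overline D\}$. For small $\e$, every term of the reference series $K^\e(f)$ has its first white noise variable outside $D$. So $K^\e(f)$ is orthogonal to every bounded function of $Z^{a,\e}$. Passing to strong limits, $K(f)$ is orthogonal to the whole $L^2$ space of the model $a$. It follows that $P_i^{\rm out}B_iX=0$.

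On the $L^2$ space of cell $i$, the projection $P_i^{\rm in}$ has rank at most $2R^3A/h$ for small $h$. The embedding is the tensor product of an isometry on cell $i$ and an isometry on the other cells. Pulling back an orthonormal basis by the adjoint of the first, we get from Lemma~\ref{l.lower} that $\|P_i^{\rm in}B_iX\|^2\le CR^3Ah$. At most $1/h$ cells contribute. The two lemmas now give
\[
cn\le\limsup_{h\to0}\sum_i\Big(\|(1-P_i)B_iX\|^2+\|P_i^{\rm in}B_iX\|^2\Big)\le CR^{-2}n+CR^3A .
\]
The constants do not depend on $n$ or $R$. Taking $R$ large and then $n$ large gives a contradiction.

\subsection{Proving Lemma~\ref{l.upper}}
We use two more properties of the planar SHF. The first is its second moment \cite{BC,GQT}; see \cite[Section~2.2]{GT}. It says that the covariance of $Z^0_{s,t}(g_1,g_1')$ and $Z^0_{s,t}(g_2,g_2')$ is the integral of $f^{g_1,g_1'}_{s,t}f^{g_2,g_2'}_{s,t}$ against
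\begin{equation}\label{Gflat}
4\pi\,\mathsf j(v-u)\,p_{(v-u)/2}(x-y)\,\d u\,\d x\,\d v\,\d y,\qquad\mathsf j(t)=\int_0^\infty\frac{t^{r-1}}{\Gamma(r)}\,\d r .
\end{equation}
A product of two such functions with different time intervals can be rewritten over the intersection of the intervals. The approximation in the proof of Lemma~\ref{l.cluster} then shows that \eqref{Gflat} is the measure $G$ of the reference model. We put $J_0(t)=4\pi\int_0^t\mathsf j$, which is comparable to $1/|\log t|$ for $t\le\frac12$.

The second property is the fourth moment bound of \cite[Lemma~3.1]{Tsai}, in the form used in \cite[Section~2.3.1]{GT}. Fix $Y=Z^0_{s_0,t_0}(g,g')$ with $g,g'\in C_c(\R^2)$. For $[s,t]\subset[s_0,t_0]$, let $\F_{\rm rest}$ be generated by the noise outside $(s,t)$. Then
\begin{equation}\label{fourth}
\EE\big|Y-\EE[Y|\F_{\rm rest}]\big|^4\le C(t-s)^{5/4}.
\end{equation}
(Any exponent below $3/2$ is allowed there.)

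\begin{lemma}\label{l.dense}
Variables of the form $\mathrm{const}+K_{h_0}(FQ)$, with $h_0$ a power of $1/2$ and $F$ continuous and compactly supported, are dense in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.1]{GT} and the continuity of $Z^0$, it suffices to approximate $X=\Psi(Y)$. Here $\Psi\in C_c^\infty(\R^N)$, and $Y$ is a vector of coordinates of $Z^0$ with dyadic times. Take $h$ so small that these times are cell boundaries.

In the $L^2$ space of cell $i$, project onto the closed span of the constants and the $K(f)$. Let $\Pi_i$ be this projection tensored with the identity. Let $U$ be the conditional expectation of $Y$ given the other cells. By \eqref{ZK} and \eqref{concat}, $\Pi_i$ fixes the components of $Y$. It therefore fixes $\Psi(U)+\nabla\Psi(U)\cdot(Y-U)$. Taylor's formula and \eqref{fourth} give
\[
\|(1-\Pi_i)X\|^2\le C\,\EE|Y-U|^4\le Ch^{5/4}.
\]
The $\Pi_i$ commute, and $X$ depends on $O(1/h)$ cells. Hence
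\[
\Big\|X-\prod_i\Pi_iX\Big\|^2\le\sum_i\|(1-\Pi_i)X\|^2\le Ch^{1/4}.
\]
Finally, $\prod_i\Pi_iX$ is a constant plus an element of the range of $K_h$. Since $Q$ is positive and continuous, the functions $FQ$ are dense in $L^2(G_h)$.
\end{proof}

The square root of the sum in Lemma~\ref{l.upper} is a seminorm in $X$, bounded by $\|X\|$ for every $h$. It is thus enough to treat $X=K_{h_0}(FQ)$ as in Lemma~\ref{l.dense}, with a constant independent of $F$ and $h_0$. Applying \eqref{concat} in each cell of mesh $h_0$ gives $X=K_h(FQ)$ for $h<h_0$. Here $F$ is evaluated on the chain of mesh $h_0$ determined by the finer chain.

Suppose that $i$ is marked, and put $H=u_+-v_-\in[h^{1/2},2h^{1/4}]$. Call $\omega$ \emph{good} if $v_-$ and $u_+$ lie in the same cell of mesh $h_0$, and $|x_+-y_-|\le|\log h|\sqrt H$.

We first discard the other chains. Use \eqref{Gflat} and $p_t^2=(4\pi t)^{-1}p_{t/2}$. By Lemma~\ref{l.cluster}(3), the parts of the chain before and after cell $i$ can each be merged into one cluster. The chains in which a given $i$ is marked then have $F^2Q^2G_h$-mass at most
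\[
C_F\cdot h\cdot h^{-1}\cdot hJ_0(h)\cdot|\log h|\le C_Fh .
\]
The four factors come from $v_-$, the first gap, the cluster $\cl$, and the second gap. In the relevant time interval, only $O(h^{-3/4})$ cells lie within $2h^{1/4}$ of a boundary of mesh $h_0$. Moreover, under $Q^2G_h$ and given the times and the first spatial point, $x_+-y_-$ is a centered Gaussian with covariance $(H/2)I$. So the total mass of the chains with $\omega$ not good, summed over $i$, is at most $C_F(h^{1/4}+e^{-|\log h|^2})$. This tends to zero.

If $\omega$ is good, then $F$ does not depend on $\cl$. So $FQ$, as a function of $\cl$, is a multiple of $e_\omega$. It remains to show that for good $\omega$, in $L^2(G)$ restricted to cell $i$,
\begin{equation}\label{smooth}
\operatorname{dist}\big(e_\omega,\{\text{functions of the box containing }(u,x)\}\big)^2\le C(R^{-2}+h^{2/5})\,\|e_\omega\|^2 .
\end{equation}
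Indeed, integrating \eqref{smooth} over $\omega$ and summing over $i$ bounds the good part by $C(R^{-2}+h^{2/5})\sum_i\|B_iX\|^2$, and the last sum is at most $\|X\|^2$.

Write $e_\omega=p_H(x_+-y_-)\,e\,r$, where $e(\cl)=p_{u-v_-}(x-y_-)$. Since $\omega$ is good and $h/H\le h^{1/2}$, the formula for $p_t$ gives, for small $h$,
\[
|\log r(\cl)|\le C\Big(\frac hH|\log h|^2+\frac{|\log h|\,|y-y_-|}{\sqrt H}+\frac{|y-y_-|^2}H\Big)\le h^{1/5}\Big(1+\frac{|y-y_-|^2}h\Big).
\]
Under $G$ on cell $i$, the pair $(u,x)$ has density $J_0((i+1)h-u)$. Given $(u,x,v)$, the vector $y-x$ is a centered Gaussian with covariance at most $hI$. As $u-v_-\in(h,3h)$, we get
\[
\|e\|^2\ge cJ_0(h/2)\ge c'J_0(h),\qquad\|e(r-1)\|^2\le Ch^{2/5}J_0(h).
\]
Finally, replacing $(u,x)$ by a corner of its box changes $e$ by at most $C(Rh)^{-1}e^{-|x-y_-|^2/Ch}$. The squared norm of this error is at most $CR^{-2}J_0(h)$. This proves \eqref{smooth} and Lemma~\ref{l.upper}. \qed

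\subsection{Proving Lemma~\ref{l.lower}}
Realize $\N_n$ on $n$ disjoint copies of $\R^2/\mathbb Z^2$, with the reference coupling. Then $G$ is a sum of $n$ copies of one translation invariant measure. Let $J(t)$ be the $G$-mass of $\{v-u\le t\}$, per unit time and unit area. We have
\begin{equation}\label{Jtorus}
J_0(t)\le J(t)\le C/|\log t|,\qquad t\le\tfrac12 .
\end{equation}
The upper bound follows from \eqref{renewal} and \eqref{marginal}. For the lower bound, note that each factor of \eqref{density} on the torus is the periodization of the planar factor. Expand the product and keep only the terms that come from pairs of planar paths. Thus $G^\e$ dominates the projection of the planar measure restricted to $x\in[0,1)^2$, and the same holds in the limit.

For a small dyadic $\tau>0$, let $X_n=K(\1_{0<u\le v<\tau})$. Then $\|X_n\|^2\le n\tau J(\tau)$. By \eqref{concat}, $\sum_i\|B_iX_n\|^2$ is the $Q^2G_h$-mass of the chains in $(0,\tau)$ that have a marked cell. In the next two paragraphs, constants do not depend on $n$ or $\tau$, and $h$ is small depending on $\tau$.

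Put $\kappa(t)=\int q_t(x,y)^2\,\d y$, which is comparable to $1/t$ for $t\le1$. Merge the parts before and after cell $i$, and integrate out the spatial variables. The mass of the chains in which $i$ is marked equals
\begin{equation}\label{mass}
n\int J(v_-)\,\d v_-\;\kappa(u-v_-)\,\d u\,J(\d v-u)\;\kappa(u_+-v)\,\d u_+\;J(\tau-u_+).
\end{equation}
Here $v_-$ ranges over cell $i-2$, $u\le v$ over cell $i$, and $u_+$ over the cells $i+m$ with $h^{-1/2}\le m\le h^{-3/4}$. If cell $i$ lies in $(\tau/3,2\tau/3)$, then by \eqref{Jtorus} this is comparable to $nJ(\tau)^2\,hJ(h)|\log h|$, and hence to $nhJ(\tau)^2$.

Now require in addition that some $j>i$ is marked. Merge the part of the chain from $u_+$ through cell $j-2$ into one cluster. Summed over $j$, its mass is at most $J(\tau)$. The next gap, the cluster in cell $j$ and the gap after it contribute at most $CJ(h)|\log h|\le C$. The rest of the chain contributes at most $J(\tau)$. So the last factor of \eqref{mass} is replaced by at most $CJ(\tau)^2$. Therefore the chains in which $i$ is the \emph{last} marked cell have mass at least $nhJ(\tau)^2(c-CJ(\tau))$. Fix $\tau$ with $CJ(\tau)<c/2$. Summing these disjoint events over $i$ gives $\sum_i\|B_iX_n\|^2\ge c'n$.

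For the last bound, note that the cell $i$ component of $B_iX_n$ lies in the range of $K$. We may thus assume that $P$ projects onto $K(f)$, where $f$ is supported in cell $i$ and $\|f\|=1$. After merging, the points $(v_-,y_-)$ and $(u_+,x_+)$ each have density at most $J(\tau)$. Hence
\[
\|(P\otimes1)B_iX_n\|^2\le C\int\langle f,e_\omega\rangle^2\,\d v_-\,\d y_-\,\d u_+\,\d x_+ .
\]
By \eqref{eomega} and the Cauchy--Schwarz inequality, with integrals over cell $i$,
\[
\langle f,e_\omega\rangle^2\le\int q_{u-v_-}(y_-,x)\,\d G\ \cdot\int f^2\,q_{u-v_-}(y_-,x)\,q_{u_+-v}(y,x_+)^2\,\d G .
\]
The first factor is at most $hJ(h)$. In the second, integration over $(v_-,y_-)$ gives $h$, and integration over $(u_+,x_+)$ gives at most $C|\log h|$. The total is at most $Ch^2J(h)|\log h|\le Ch^2$. This proves Lemma~\ref{l.lower}. \qed

\appendix
\section{Flattening a surface}
This appendix proves Lemma~\ref{l.flat}, which completes the proof of Theorem~\ref{t.main}. We construct $\psi$ with the following property. For each small $r$ there is a set $N_r\subset M$, with $|N_r\cap M_j|\le Cr^{1/4}$ for all $j$, such that
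\begin{equation}\label{iso}
\big||\psi(x)-\psi(y)|-d(x,y)\big|\le Cr^{9/8}\qquad\text{if }x,y\notin N_r\text{ and }d(x,y)\le r .
\end{equation}

\emph{Step 1: \eqref{iso} implies \eqref{flat}.} We may assume that $t$ is small. Take $r=\sqrt t\,|\log t|$ and $x\in M_j$. The pairs $(x,y)$ not covered by \eqref{iso} have $q_t$-mass at most $Cr^{1/4}$. This follows from \eqref{heat}, the symmetry of $q_t$, and the fact that boundedly many pieces are near $M_j$. On the other pairs, $|q_t-p_t|\le C+Ct^{-3/2}r^{9/8}$, and these pairs have measure at most $Cr^2$. For $x\in D$, both kernels are probability densities in $y\in\R^2$. Hence
\[
\int_{D_j\times\R^2}|q_t-p_t|=2\int_{D_j\times\R^2}(q_t-p_t)_+\le C\big(r^{1/4}+t^{-3/2}r^{25/8}\big)\le Ct^\alpha .
\]
For the mollifiers, take $r=C\e$ and use that their masses are $1+O(\e^2)$. The same argument gives the bound $C\e^{1/8}$.

\emph{Step 2: pieces and charts.} For small $r_0$, let $\{o_j\}$ be a maximal $r_0$-separated set. Assign each ball $B(o_j,r_0/2)$ to $M_j$. Assign every other point to the first $j$ for which $B(o_j,r_0)$ contains it. The boundary of $M_j$ lies in a bounded number of geodesic circles. Put $a_j=\sum_{i\le j}|M_i|$ and $D_j=(0,1)\times(a_{j-1},a_j)$.

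Start from normal coordinates on $B(o_j,2r_0)$, and replace the first coordinate by the integral of the area density in that coordinate. The new chart preserves area. In it, the metric is $\sigma(x)^2$, where $\sigma(x)$ is symmetric, has determinant one, is close to $I$, and is Lipschitz in $x$. Also
\begin{equation}\label{dist}
d(x,y)=|\sigma(x)(x-y)|+O(|x-y|^2).
\end{equation}
All bounds are uniform in $j$. We fix $j$ and regard the interior of $M_j$ as a planar set.

\emph{Step 3: cutting and pasting.} For $n=0,1,\dots$ in turn, consider the open dyadic squares of side $2^{-n}$ that lie in $M_j$ or in $D_j$ and are disjoint from the squares already chosen there. Pair off as many as possible, one from each set, and call these \emph{chosen}. After step $n$, one of the two sets has no such square left. Its uncovered part then lies within $C2^{-n}$ of its boundary, up to a null set. The two uncovered parts have equal area, so both have area at most $C2^{-n}$. Translating each chosen square to its partner defines an area-preserving bijection $\pi:M_j\to D_j$.

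\emph{Step 4: correcting the metric.} Let $U\subset M_j$ be a dyadic square contained in a chosen square, with center $z_U$ and parent $U^+$. Put $A_U=\sigma(z_U)$ if $U$ is chosen, and $A_U=\sigma(z_{U^+})^{-1}\sigma(z_U)$ otherwise. In the second case, $|A_U-I|$ is at most $C$ times the side of $U$.

A matrix $A\in SL_2(\R)$ near $I$ is a product of four horizontal or vertical shears with parameters $O(|A-I|^{1/2})$. To see this, choose $ab=A_{11}-1$ with $|a|=|b|$. Then $A$ and $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ have the same diagonal factor in their $LDU$ decompositions, so they differ by one shear on each side.

A shear acts on the square $[0,\ell)^2$ by wrapping around, as in $(x_1,x_2)\mapsto(x_1+ax_2\bmod\ell,\,x_2)$. Composing four such maps gives an area-preserving, piecewise affine bijection of $U$ with linear part $A_U$. Let $S_n:M_j\to M_j$ act in this way on all the squares $U$ of side $2^{-n}$, and as the identity elsewhere. Set $\psi_n=\pi\circ S_0\circ\dots\circ S_n$. These maps have two properties.
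\begin{enumerate}
\item[(a)] $S_n$ moves every point by at most $C2^{-n}$. Outside a set of area $C2^{-n/2}$, it moves points by at most $C2^{-3n/2}$.
\item[(b)] Let $\rho>0$. For $x$ outside a set of area $C(2^{-n}+2^n\rho)$, the map $\psi_n$ is affine on $B(x,\rho)$, with linear part $\sigma(x)+O(2^{-n})$.
\end{enumerate}
For (a), discard the chosen squares of side $2^{-n}$ and the points that wrap around. For (b), discard the points still uncovered after step $n$. At the other points the matrices $A_U$ telescope to $\sigma(z_U)$, where $U\ni x$ has side $2^{-n}$, and all partial products are bounded. The $C\rho$-neighborhood of the discontinuities at level $k$, including the boundaries of the squares, has area at most $C2^k\rho$. All maps preserve area, so summing over $k\le n$ gives (b).

\emph{Step 5: the limit.} By (a), the inverses $\chi_n=\psi_n^{-1}=S_n^{-1}\circ\chi_{n-1}$ converge uniformly to an area-preserving map $\chi$. Moreover, $|\chi-\chi_n|\le C2^{-3n/2}$ outside a set of area $C2^{-n/2}$. Apply (b) at $\chi_n(z)$ with $\rho=C2^{-3n/2}$. This gives $|\psi_n(\chi(z))-z|\le C2^{-3n/2}$ outside a set of area $C2^{-n/2}$. By the Borel--Cantelli lemma, $\psi=\lim\psi_n$ exists almost everywhere and is inverse to $\chi$. It is thus an area-preserving bijection from $M_j$ to $D_j$, and
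\[
|\psi-\psi_n|\le C2^{-3n/2}\quad\text{outside a set of area }C2^{-n/2}.
\]

Given $r$, choose $n$ with $2^{-n}$ comparable to $r^{3/4}$. Let $N_r\cap M_j$ consist of this last exceptional set, the exceptional set in (b) for $\rho=2r$, and the points within distance $r$ of $\partial M_j$. Its area is at most $Cr^{1/4}$. Points $x,y\notin N_r$ with $d(x,y)\le r$ lie in the same piece and satisfy $\psi(x)-\psi(y)=\sigma(x)(x-y)+O(r^{9/8})$. Together with \eqref{dist}, this proves \eqref{iso}. \qed

\begin{thebibliography}{99}
\bibitem{Alb} G.~Alberti. A Lusin type theorem for gradients. \emph{J. Funct. Anal.} 100 (1991).
\bibitem{KPZ} Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie and N.~Zygouras. The critical 2D KPZ process. arXiv:2610.31614.
\bibitem{BC} L.~Bertini and N.~Cancrini. The two-dimensional stochastic heat equation: renormalizing a multiplicative noise. \emph{J. Phys. A} 31 (1998).
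\bibitem{CD} F.~Caravenna and A.~Donadini. Enhanced noise sensitivity, 2D directed polymers and Stochastic Heat Flow. arXiv:2507.10379.
\bibitem{CSZ19} F.~Caravenna, R.~Sun and N.~Zygouras. The Dickman subordinator, renewal theorems, and disordered systems. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023).
\bibitem{Cha} I.~Chavel. \emph{Eigenvalues in Riemannian Geometry}. Academic Press, 1984.
\bibitem{CLY} S.~Y.~Cheng, P.~Li and S.-T.~Yau. On the upper estimate of the heat kernel of a complete Riemannian manifold. \emph{Amer. J. Math.} 103 (1981).
\bibitem{CT} J.~Clark and L.-C.~Tsai. Conditional GMC within the stochastic heat flow. arXiv:2507.16056.
\bibitem{DHP} H.~Drillick, J.~Hou and S.~Parekh. A universality result for the critical 2d stochastic heat flow. arXiv:2609.15832.
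\bibitem{EF} T.~Ellis and O.~N.~Feldheim. The Brownian web is a two-dimensional black noise. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).
\bibitem{GGH} S.~Ganguly, V.~Ginsburg and Z.~Himwich. Temperature chaos in directed polymers. arXiv:2607.18194.
\bibitem{GGHa} P.~Goldstein, Z.~Grochulska and P.~Haj{\l}asz. Constructing diffeomorphisms and homeomorphisms with prescribed derivative. arXiv:2312.13078.
\bibitem{GQT} Y.~Gu, J.~Quastel and L.-C.~Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{GT} Y.~Gu and L.-C.~Tsai. Stochastic heat flow is a black noise. arXiv:2506.16484.
\bibitem{HP} Z.~Himwich and S.~Parekh. The directed landscape is a black noise. Preprint, 2024.
\bibitem{KSS} B.~Kirchheim, E.~Spadaro and L.~Sz\'ekelyhidi~Jr. Equidimensional isometric maps. arXiv:1408.6737.
\bibitem{LR} Y.~Le~Jan and O.~Raimond. The noise of a Brownian sticky flow is black. arXiv:math/0212269.
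\bibitem{Orn} D.~Ornstein. Bernoulli shifts with the same entropy are isomorphic. \emph{Adv. Math.} 4 (1970).
\bibitem{SS} O.~Schramm and S.~Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39 (2011).
\bibitem{Tsai} L.-C.~Tsai. Stochastic heat flow by moments. arXiv:2410.14657.
\bibitem{Tsi03} B.~Tsirelson. Scaling limit, noise, stability. arXiv:math/0301237.
\bibitem{Tsi04} B.~Tsirelson. Nonclassical stochastic flows and continuous products. \emph{Probab. Surv.} 1 (2004).
\bibitem{TV} B.~Tsirelson and A.~Vershik. Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations. \emph{Rev. Math. Phys.} 10 (1998).
\end{thebibliography}
\end{document}
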